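\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{example}[theorem]{Example}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}
\setlist[enumerate]{label=(\roman*),leftmargin=*}

\newcommand{\XX}{\mathbb{X}}
\newcommand{\YY}{\mathbb{Y}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\Pt}{\mathcal{P}}
\newcommand{\Ut}{\mathcal{U}}
\newcommand{\At}{\mathcal{A}}
\DeclareMathOperator{\co}{co}

\begin{document}

\title[Integration without local convexity]{Integration, barycenters and fixed points without local convexity}
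\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct an integral in an arbitrary Hausdorff topological vector space, with no assumption on its convexity or on its dual. It rests on the fact that Radon probability measures on compact convex sets have barycenters which commute with all continuous affine maps, even when the sets have no extreme points. As a consequence, the fixed point theorems of Kakutani, Day, Hahn and Ryll-Nardzewski hold without local convexity. For each quasi-Banach space we then find the largest rearrangement invariant theory of integration that has a fundamental theorem of calculus. It contains the integrals built from galbs, and its integrable functions are those that obey every law of large numbers. In any invariant theory not contained in it, the generic primitive is nowhere differentiable.
\end{abstract}

\maketitle

\section{Introduction}
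\noindent
Let $0<p<1$. For large $n$, the vectors $n^{1-1/p}e_1,\dots,n^{1-1/p}e_n$ of $\ell_p$ are as small as we please, and yet
\[
\Big\Vert \frac1n\sum_{j=1}^n n^{1-1/p}e_j\Big\Vert_p=1 .
\]
Large averages of small vectors occur in every non-locally convex $F$-space, and they defeat the usual constructions of an integral. Continuous functions need not be Riemann integrable \cite{MO}, and the fundamental theorem of calculus can fail for those that are \cite{AA13,AA14}. Weak integrals are of no help in spaces such as $L_p$, whose dual is null. Recent work on differentiation in this setting can be found in \cite{AAW}.

One remedy is to integrate only the sums of series $\sum_j x_jf_j$ that converge fast enough. Vogt \cite{Vogt} did so in $p$-Banach spaces. Ansorena and Bello \cite{AB} replaced the exponent $p$ with a sequence space contained in the galb of the target space, a finer measure of convexity due to Turpin \cite{Turpin}. They obtained an integral, and a fundamental theorem of calculus, under further conditions on that sequence space. Their declared goal was an optimal theory of integration. Two questions lie behind that goal. How much convexity must a space have in order to carry an integral? And is there a largest integral for which the fundamental theorem of calculus holds?

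A classical result suggests looking at the range of the function instead of the whole space. If the dual of $\XX$ separates points, then every Radon probability measure on a compact convex set $K\subseteq\XX$ has a barycenter \cite[Theorem~3.27]{Rudin}. Under that hypothesis $K$ embeds affinely in a locally convex space. Roberts \cite{Roberts} discovered that general compact convex sets do not, and that they may have no extreme points (see also \cite{Kalton,KPR,JC}). Compactness still provides cluster points of Riemann sums. The difficulty is to choose among them in a way that is linear and respects the symmetries of $K$.

In this paper we answer both questions. To the first, the answer is that the space needs no convexity at all. We prove that \emph{barycenters can be assigned to all Radon probability measures, on all compact convex subsets of all Hausdorff topological vector spaces, so that the assignment is affine and commutes with every continuous affine map} (Theorem~\ref{thm:bar}). This gives an integral for the functions $hg$, where $h$ is an integrable scalar function and $g$ takes values in a compact convex set (Theorem~\ref{thm:int}). The reason is that the mean of a large independent sample from a compact convex set is almost deterministic. Its position may drift as the sample grows, so we take a limit along an ultrafilter. Example~\ref{ex:drift} shows that the drift does occur.

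It follows that \emph{continuous affine self-maps of a compact convex set have a common fixed point as soon as they preserve a common Radon probability measure} (Theorem~\ref{thm:fix}). This removes local convexity from the theorems of Kakutani \cite{Kakutani} on equicontinuous groups, of Day and Rickert \cite{Day,Rickert} on amenable topological groups, and of Hahn \cite{Hahn} and Ryll-Nardzewski \cite{RN} on distal semigroups. Their usual proofs, surveyed in \cite{Namioka11}, use functionals, convex neighborhoods or extreme points. Local convexity is well known to be superfluous for commuting affine maps and for amenable discrete groups, where finite averages suffice, and Cauty \cite{Cauty} removed it from Schauder's theorem. To the best of our knowledge, our result is new already for continuous actions of $SO(3)$.

The second question concerns a quasi-Banach space $\XX$. We call a function \emph{strongly integrable} if it is the image of a Bochner integrable function under a bounded operator from a Banach space into $\XX$. This class contains those of \cite{Vogt,AB}, and it is strictly larger even for $\XX=L_p$. Although its definition involves a Banach space, the class is intrinsic: \emph{a function on $[0,1]$ is strongly integrable if and only if it obeys every law of large numbers that indicator functions obey} (Theorem~\ref{thm:lln}). It is also optimal. Consider any complete metrizable space of $\XX$-valued functions on $[0,1]$ obtained from the simple functions by means of a rearrangement invariant gauge for which integration over intervals is continuous. Then \emph{either all its members are strongly integrable, or its generic member has a nowhere differentiable primitive} (Theorem~\ref{thm:opt}).

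Several of our tools have a history. Gromov and Milman \cite{GM} were the first to obtain fixed points by combining concentration of measure with compactness. The law of large numbers serves as a definition of integrability in Banach spaces in Talagrand's work \cite{Talagrand}. Integrability relative to a bounded disk is a classical device in locally convex spaces (see \cite{Thomas}). The model for Theorem~\ref{thm:opt} is the existence of nowhere differentiable Pettis primitives, proved by Dilworth and Girardi \cite{DG}.

Section~\ref{sec:term} fixes the notation. Barycenters are constructed in Section~\ref{sec:bar}, the integral in Section~\ref{sec:int}, and fixed points in Section~\ref{sec:fix}. In Section~\ref{sec:strong} we turn to quasi-Banach spaces and characterize strong integrability. Section~\ref{sec:ftc} contains the optimality theorem.

\section{Terminology}\label{sec:term}
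\noindent
Topological vector spaces are real or complex, and always Hausdorff. An \emph{$F$-space} is a complete metrizable one. By the Aoki--Rolewicz theorem, every quasi-Banach space can be renormed, for some $0<p\le1$, so that $\Vert x+y\Vert^p\le\Vert x\Vert^p+\Vert y\Vert^p$. It is then called a \emph{$p$-Banach space}, and its quasi-norm is continuous. We refer to \cite{KPR} for these spaces and to \cite{DU} for the Bochner integral.

A \emph{compact disk} is a compact, convex and balanced set. Sums of compact disks are compact disks. Every compact convex set $K$ lies in a compact disk. Indeed, $K_0=[0,1]K$ is compact and convex, and the absolutely convex hull of $K$ lies in $K_0-K_0$, or in $(K_0-K_0)+i(K_0-K_0)$ in the complex case. We will often use that compact sets are absorbed by every neighborhood of zero.

If $K$ is a compact Hausdorff space, $\Pt(K)$ is the weak* compact set of Radon probability measures on $K$, and $\mu^{\otimes n}\in\Pt(K^n)$ is the Radon product of $n$ copies of $\mu$. A map $g$ from a measurable space into $K$ is \emph{measurable} if $\varphi\circ g$ is measurable for all $\varphi\in C(K)$. Its \emph{law} under a probability measure $\nu$ is the measure $g_*\nu\in\Pt(K)$ that represents $\varphi\mapsto\int\varphi\circ g\,d\nu$. Enlarging $K$ does not affect these notions, by Tietze's theorem. A pair of measurable maps is measurable into the product, by the Stone--Weierstrass theorem. For metrizable $K$ we recover Borel measurability.

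Lebesgue measure on $[0,1]$ is denoted by $m$. If $\XX$ is a quasi-Banach space, $L_0(\XX)$ is the $F$-space of a.e.\ limits of simple functions from $[0,1]$ to $\XX$, with convergence in measure. We write $\Vert f\Vert_1$ for the integral of $\Vert f(\cdot)\Vert$. \emph{Partitions} of $[0,1]$ are finite and consist of sets of positive measure, and null sets are ignored.

\section{Barycenters in compact convex sets}\label{sec:bar}
\noindent
Everything in this section comes from the following estimate for random signs.

\begin{lemma}\label{lem:signs}
Let $D$ be a compact disk in a topological vector space and let $U$ be a neighborhood of zero. There is a constant $C$ such that
\[
\PP\Big(\frac1n\sum_{i=1}^n\varepsilon_ix_i\notin U\Big)\le\frac{C}{\sqrt n},\quad n\in\NN,\ x_1,\dots,x_n\in D,
\]
where $\PP$ is the uniform probability on the signs $\varepsilon\in\{-1,1\}^n$.
\end{lemma}

\begin{proof}
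Choose a balanced neighborhood of zero $V$ with $V+V+V+V\subseteq U$, a number $\delta>0$ with $2\delta D\subseteq V$, and a cover of $D$ by $M$ translates of $V$. The map $S(\varepsilon)=n^{-1}\sum_i\varepsilon_ix_i$ takes values in $D$. Hence there is a vector $y$ such that $A=S^{-1}(y+V)$ has probability at least $1/M$.

Let $\phi(\varepsilon)$ be the least number of signs that must be changed to move $\varepsilon$ into $A$. Changing one sign changes $\phi$ by at most $1$. So the martingale obtained by revealing the signs one at a time has increments bounded by $1$, and the variance of $\phi$ is at most $n$. Since $\phi$ vanishes on $A$, we get $\PP(A)(\EE\phi)^2\le n$. By Markov's inequality,
\[
\PP(\phi>\delta n)\le\frac{\sqrt M}{\delta\sqrt n}.
\]

If $\varepsilon$ and $\varepsilon'$ differ in at most $\delta n$ places, then $S(\varepsilon)-S(\varepsilon')\in2\delta D$, because $D$ is convex and balanced. Thus $S(\varepsilon)\in y+V+V$ whenever $\phi(\varepsilon)\le\delta n$. If also $\phi(-\varepsilon)\le\delta n$, then
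\[
2S(\varepsilon)=S(\varepsilon)-S(-\varepsilon)\in V+V+V+V,
\]
and so $S(\varepsilon)\in U$. The lemma holds with $C=2\sqrt M/\delta$.
\end{proof}

Let $K$ be a compact convex set and $\mu\in\Pt(K)$. We denote by $\mu^{[n]}\in\Pt(K)$ the image of $\mu^{\otimes n}$ under the map $x=(x_i)_{i=1}^n\mapsto\overline x=n^{-1}\sum_ix_i$.

\begin{proposition}\label{prop:dirac}
Every weak* cluster point of $(\mu^{[n]})_{n=1}^\infty$ is a Dirac measure.
\end{proposition}

\begin{proof}
Suppose that the support of a cluster point $\nu$ contains two different points $u$ and $v$. Pick a closed neighborhood of zero $U$ with $u-v\notin U$. There are continuous $\varphi,\psi\colon K\to[0,1]$ with $\varphi(u)=\psi(v)=1$ such that $\varphi(u')\psi(v')=0$ whenever $u'-v'\in U$. Then
\[
\int\varphi\,d\mu^{[n]}\int\psi\,d\mu^{[n]}
\le\mu^{\otimes2n}\Big\{(x,y)\in K^n\times K^n\colon\frac1n\sum_{i=1}^n(x_i-y_i)\notin U\Big\}.
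\]
Exchanging $x_i$ with $y_i$ preserves $\mu^{\otimes 2n}$. So the right-hand side does not change if we insert signs $\varepsilon_i$ in the sum. We average over the signs and apply Lemma~\ref{lem:signs} to a compact disk containing $K-K$. This bounds the right-hand side by $C/\sqrt n$. Hence $\int\varphi\,d\nu\int\psi\,d\nu=0$, although both factors are positive.
\end{proof}

From now on, $\Ut$ is a fixed free ultrafilter on $\NN$.

\begin{definition}
The \emph{barycenter} of $\mu\in\Pt(K)$ is the point $b(\mu)\in K$ such that $\lim_{\Ut}\mu^{[n]}=\delta_{b(\mu)}$.
\end{definition}

\begin{theorem}\label{thm:bar}
Let $K$ and $K'$ be compact convex subsets of topological vector spaces, and let $\mu,\mu'\in\Pt(K)$.
\begin{enumerate}
\item\label{bar:nat} If $\Psi\colon K\to K'$ is continuous and affine, then $b(\Psi_*\mu)=\Psi(b(\mu))$.
\item\label{bar:mv} If $C\subseteq K$ is closed and convex and $\mu(C)=1$, then $b(\mu)\in C$. In particular, $b(\delta_x)=x$.
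\item\label{bar:cl} If $\varphi\colon K\to\RR$ is continuous and affine, then $\varphi(b(\mu))=\int\varphi\,d\mu$.
\item\label{bar:aff} $b(t\mu+(1-t)\mu')=t\,b(\mu)+(1-t)\,b(\mu')$ for $0\le t\le1$.
\end{enumerate}
\end{theorem}

\begin{proof}
We have $(\Psi_*\mu)^{[n]}=\Psi_*(\mu^{[n]})$, and $\Psi_*$ is weak* continuous. This gives \ref{bar:nat}. In \ref{bar:mv}, all the measures $\mu^{[n]}$ are carried by $C$, and hence so is their limit. On a real interval, $b$ is the mean by the weak law of large numbers. So \ref{bar:cl} follows from \ref{bar:nat}.

For a measurable map $g$ from a probability space into a compact convex set, write $b[g]$ for the barycenter of its law. By \ref{bar:nat}, it does not depend on the set chosen to contain the range. Applying \ref{bar:nat} to the two projections of a product and to their linear combinations, we obtain
\begin{equation}\label{eq:lin}
b[(g,g')]=(b[g],b[g']),\qquad b[\alpha g+\alpha'g']=\alpha\,b[g]+\alpha'\,b[g'].
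\end{equation}
In the second identity, $g$ and $g'$ take values in the same vector space and $\alpha,\alpha'$ are scalars.

To prove \ref{bar:aff}, consider the coordinates $(x,x',s)$ of $K\times K\times[0,1]$ with the measure $\mu\otimes\mu'\otimes m$. If $I$ is an interval, the law of $\chi_I(s)x$ depends only on the length $t$ of $I$. Put $\beta(t)=b[\chi_I(s)x]$. By \eqref{eq:lin}, $\beta$ is additive, so $\beta(t)=t\,b(\mu)$ for rational $t$. The pair $(\chi_I(s)x,\chi_I(s))$ takes values in the compact convex set
\[
\{(ry,r)\colon y\in K,\ 0\le r\le1\},
\]
and its barycenter is $(\beta(t),t)$. Hence $\beta(t)\in tK$, and $\beta(t)\to0$ as $t\to0$. It follows that $\beta(t)=t\,b(\mu)$ for all $t$. The same applies to $\mu'$. Finally, $\chi_{[0,t]}(s)x+\chi_{(t,1]}(s)x'$ has law $t\mu+(1-t)\mu'$, and \eqref{eq:lin} yields \ref{bar:aff}.
\end{proof}

\section{An integral in arbitrary topological vector spaces}\label{sec:int}
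\noindent
Let $\XX$ be a topological vector space and $(\Omega,\Sigma,\mu)$ a measure space. Given a measurable map $g$ from $\Omega$ into a compact disk $D\subseteq\XX$ and a finite positive measure $\nu$ on $\Sigma$, we set
\[
\langle g,\nu\rangle=\nu(\Omega)\,b\big(g_*(\nu/\nu(\Omega))\big)\in\nu(\Omega)D,
\]
with $\langle g,0\rangle=0$. By \eqref{eq:lin} and Theorem~\ref{thm:bar}~\ref{bar:aff}, this expression is linear in $g$, and additive and positively homogeneous in $\nu$. It depends only on the $\nu$-a.e.\ class of $g$.

\begin{lemma}\label{lem:dens}
If $\theta\colon\Omega\to[0,1]$ is measurable, then $\langle\theta g,\nu\rangle=\langle g,\theta\nu\rangle$.
\end{lemma}

\begin{proof}
For $\theta=\chi_A$, split $\nu$ as $\chi_A\nu+\chi_{\Omega\setminus A}\nu$. The case of simple $\theta$ follows. In general, $\theta=\theta'+\theta''$ with $\theta'\ge0$ simple and $0\le\theta''\le\varepsilon$. Both $\langle\theta''g,\nu\rangle$ and $\langle g,\theta''\nu\rangle$ lie in $\varepsilon\nu(\Omega)D$. So the difference between the two sides of the identity lies in $2\varepsilon\nu(\Omega)D$ for every $\varepsilon>0$, and it is zero.
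\end{proof}

\begin{definition}
A function $f\colon\Omega\to\XX$ is \emph{compactly integrable} if $f=hg$ a.e., where $0\le h\in L_1(\mu)$ and $g$ is a measurable map into a compact disk. We then write $f\in L_1^c(\mu,\XX)$ and
\[
\int_\Omega f\,d\mu=\langle g,h\mu\rangle,\qquad\int_Af\,d\mu=\int_\Omega\chi_Af\,d\mu,\quad A\in\Sigma.
\]
\end{definition}

\begin{theorem}\label{thm:int}
The set $L_1^c(\mu,\XX)$ is a vector space, and the integral is a well-defined linear map on it. Moreover, the following hold for $f\in L_1^c(\mu,\XX)$.
\begin{enumerate}
\item\label{int:el} $\int xh\,d\mu=x\int h\,d\mu$ for all $x\in\XX$ and $h\in L_1(\mu)$.
\item\label{int:op} $\int T\circ f\,d\mu=T(\int f\,d\mu)$ for every continuous linear map $T$ from $\XX$ into a topological vector space.
\item\label{int:inv} $\int f\circ\sigma\,d\mu'=\int f\,d\mu$ for every measure-preserving map $\sigma\colon(\Omega',\mu')\to(\Omega,\mu)$.
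\item\label{int:ca} The set function $A\mapsto\int_Af\,d\mu$ is countably additive.
\item\label{int:mv} If $\mu(\Omega)=1$ and $f$ takes values in a closed convex set $C$, then $\int f\,d\mu\in C$.
\item\label{int:B} If $\XX$ is a Banach space, every Bochner integrable function is compactly integrable, with the same integral.
\end{enumerate}
\end{theorem}

\begin{proof}
Let $f=hg$, with $g$ taking values in the compact disk $D$. If $h\le H\in L_1(\mu)$ and $\theta=h/H$, where $0/0=0$, then $f=H\cdot\theta g$, and $\langle\theta g,H\mu\rangle=\langle g,h\mu\rangle$ by Lemma~\ref{lem:dens}. So any two representations, of the same function or of different ones, can be given a common weight $H$. Once $H$ is fixed, the other factor is determined $H\mu$-a.e. This proves the first assertion.

Statements \ref{int:el}, \ref{int:op} and \ref{int:inv} follow from linearity, Theorem~\ref{thm:bar} and the definition. Since $\int_Af\,d\mu\in(\int_Ah\,d\mu)D$, we get \ref{int:ca}. For \ref{int:mv}, note that on $A_k=\{h\le k\}$ the function $f$ takes values a.e.\ in the compact convex set $C\cap kD$. Hence $\int_{A_k}f\,d\mu\in\mu(A_k)C$, and we let $k\to\infty$.

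A Bochner integrable function can be written as $f=\sum_nh_ny_n$ with $\sum_n\Vert h_n\Vert_1<\infty$ and $\Vert y_n\Vert\to0$. If $h=\sum_n|h_n|$, then $f/h$ takes values in the closed absolutely convex hull of $(y_n)$, which is compact. The two integrals agree by \ref{int:el} and by \ref{int:op} applied to functionals.
\end{proof}

Two examples mark the limits of this construction. The first shows that compact convex sets cannot be replaced with closed bounded convex sets.

\begin{example}\label{ex:bdd}
Let $\XX$ be the $c_0$-sum of the real spaces $\ell_{1/2}^k$, $k\in\NN$. Let $C$ consist of the vectors of $\XX$ whose $k$th block is non-negative and has sum $1/k$, for every $k$. This set is closed and convex, lies in the unit ball, and contains $x=(e_1/k)_{k=1}^\infty$. The compact group $G=\prod_k\mathbb Z/k\mathbb Z$ acts continuously on $\XX$ by rotating the blocks, and it preserves $C$. The sequence whose $k$th block is $(k^{-2},\dots,k^{-2})$ is not in $\XX$, since all its blocks have quasi-norm one. So $G$ has no fixed point in $C$. For the same reason, the orbit map $G\to C$ of $x$ has no Haar integral compatible with the coordinate functionals.
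\end{example}

The second shows that the limit along $\Ut$ cannot be replaced with an ordinary limit.

\begin{example}\label{ex:drift}
Let $0<p<1$. Roberts proved that every $x\in L_p$ is a \emph{needle point} (see \cite[Chapter~9]{KPR}). That is, for each $\varepsilon>0$ there is a finite set $F$ in the ball of radius $\varepsilon$ such that $x$ is within $\varepsilon$ of $\co F$, and each point of $\co F$ is within $\varepsilon$ of the segment $[0,x]$. Start from a smaller $\varepsilon$, repeat points of $F$, and translate them slightly. We obtain vectors $z_1,\dots,z_r$ with the same properties and with mean exactly $x$. Call them an $\varepsilon$-needle for $x$.

Fix $u\ne0$ in $L_p$. Put $y_k=0$ for even $k$ and $y_k=u$ for odd $k$. We construct simple functions $f_k$ on $[0,1]$ with integral $y_k$, starting from $f_0=0$. Given $f_k$, the finite-dimensional law of large numbers provides $n_k$, larger than the previous ones, such that the mean of $n_k$ independent copies of $f_k$ is within $2^{-k}$ of $y_k$ with probability at least $1-2^{-k}$. Let $x_1,\dots,x_s$ be the values of $f_k$, and let $\varepsilon^p=2^{-k}/\max\{s,n_k\}$. For each $l$, take an $\varepsilon$-needle $(z_i)_{i=1}^r$ for $y_{k+1}-x_l$. Split $\{f_k=x_l\}$ into $r$ parts of equal measure, and let $f_{k+1}=x_l+z_i$ on the $i$th part.

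Let $C_k$ be the convex hull of $u$ and the values of $f_0,\dots,f_k$. It contains the segments $[x_l,y_{k+1}]$. So, in the metric $\Vert x-y\Vert^p$, each point of $C_{k+1}$ is within $s\varepsilon^p\le2^{-k}$ of $C_k$. Hence $K=\overline{\bigcup_kC_k}$ is compact and convex. The sequence $(f_k)$ converges uniformly to a function $f\colon[0,1]\to K$, and $\Vert f-f_k\Vert^p\le2^{1-k}/n_k$ everywhere. Therefore the law $\mu$ of $f$ satisfies
\[
\mu^{[n_{2k}]}\to\delta_0,\qquad\mu^{[n_{2k+1}]}\to\delta_u .
\]
Thus $\int f\,dm$ depends on $\Ut$. Since the integrals of the simple functions $f_k$ diverge, no integral for $K$-valued functions can satisfy the bounded convergence theorem.
\end{example}

\section{Common fixed points of affine maps}\label{sec:fix}
\noindent
In this section, $K$ is a nonempty compact convex subset of an arbitrary topological vector space.

\begin{theorem}\label{thm:fix}
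A family $S$ of continuous affine self-maps of $K$ has a common fixed point if and only if there is $\mu\in\Pt(K)$ with $s_*\mu=\mu$ for all $s\in S$.
\end{theorem}

\begin{proof}
If $\mu$ is invariant, then $s(b(\mu))=b(s_*\mu)=b(\mu)$ for all $s\in S$. If $x$ is fixed, then $\delta_x$ is invariant.
\end{proof}

The existence of an invariant measure does not involve the linear structure, so the classical criteria apply. A topological group is \emph{amenable} if each of its continuous actions on a nonempty compact Hausdorff space preserves a Radon probability measure. A semigroup $S$ of continuous self-maps of such a space is \emph{distal} if $\lim_is_ix=\lim_is_iy$, for a net $(s_i)$ in $S$, forces $x=y$. By a theorem of Furstenberg \cite{Furstenberg}, every distal semigroup preserves a Radon probability measure (see \cite{Namioka72,Namioka11} for this generality). A pseudometric $d$ \emph{fragments} $K$ if every nonempty subset of $K$ has nonempty relatively open subsets of arbitrarily small $d$-diameter.

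\begin{corollary}\label{cor:fix}
A semigroup $S$ of continuous affine self-maps of $K$ has a common fixed point in each of the following cases.
\begin{enumerate}
\item\label{fix:D} $S$ is given by a continuous action of an amenable topological group, for instance a compact one.
\item\label{fix:K} $S$ is an equicontinuous group of homeomorphisms.
\item\label{fix:H} $S$ is distal.
\item\label{fix:RN} For all $x\ne y$ in $K$ there is a pseudometric $d$ that fragments $K$ and satisfies $\inf_{s\in S}d(sx,sy)>0$.
\end{enumerate}
\end{corollary}

\begin{proof}
We need an invariant measure. It exists by definition in case \ref{fix:D}, and by Furstenberg's theorem in case \ref{fix:H}. Equicontinuous groups are distal, which settles \ref{fix:K}.

For \ref{fix:RN} we use an argument of Namioka \cite{Namioka72}. It suffices to show that $S$ is distal on a minimal nonempty closed invariant set $M$. Suppose that $x\neq y$ in $M$ and $\lim_is_ix=\lim_is_iy=z$. Take $d$ as in \ref{fix:RN}, and a nonempty relatively open set $O\subseteq M$ whose diameter is less than $\inf_sd(sx,sy)$. By minimality, $sz\in O$ for some $s\in S$. Then $ss_ix$ and $ss_iy$ eventually lie in $O$, which is impossible.
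\end{proof}

For locally convex spaces, these are the theorems of Day and Rickert, Kakutani, Hahn, and Ryll-Nardzewski. In the last one, $K$ carries the weak topology and $d$ comes from a continuous seminorm. By Example~\ref{ex:bdd}, compactness of $K$ is needed even for compact abelian groups.

\section{Strongly integrable functions}\label{sec:strong}
\noindent
For the rest of the paper, $\XX$ is a $p$-Banach space, $0<p\le1$. We write $C_p$ for constants that depend only on $p$.

\begin{definition}
A function $f\colon\Omega\to\XX$ is \emph{strongly integrable} if $f=Tg$ a.e., where $g$ is Bochner integrable with values in a Banach space $E$ and $T\colon E\to\XX$ is a bounded linear map. These functions form a vector space, which we denote by $L_1^s(\mu,\XX)$.
\end{definition}

By Theorem~\ref{thm:int}, such a function is compactly integrable, and
\begin{equation}\label{eq:T}
\int_Af\,d\mu=T\Big(\int_Ag\,d\mu\Big),\quad A\in\Sigma.
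\end{equation}
So its integral depends neither on $\Ut$ nor on the factorization. Through \eqref{eq:T}, strongly integrable functions inherit the theorems of Fubini and Birkhoff, and the Lebesgue differentiation theorem in $\RR^d$.

\subsection{Factorization and galbs}
Given $x=(x_j)_{j=1}^n$ in $\XX$ and $u\in[0,\infty)^n$, we put
\[
\Phi_x(u)=\sup\Big\{\sum_{l=1}^r\Big\Vert\sum_{j=1}^nu_{l,j}\,x_j\Big\Vert\colon r\in\NN,\ u_l\in[0,\infty)^n,\ \sum_{l=1}^ru_l=u\Big\}.
\]
This is finite, because the quasi-norm is equivalent to a norm on the span of $x$.

\begin{lemma}\label{lem:fin}
For each $a\in(0,\infty)^n$ there are $T\colon\ell_1^n\to\XX$ and $y_1,\dots,y_n\in\ell_1^n$ such that $\Vert T\Vert\le4^{1/p}$, $Ty_j=x_j$ for all $j$, and $\sum_ja_j\Vert y_j\Vert=\Phi_x(a)$.
\end{lemma}

\begin{proof}
The function $\Phi_x$ is superadditive and positively homogeneous, hence concave. Let $w$ be a supergradient at the interior point $a$. By homogeneity, $\Phi_x(u)\le\sum_jw_ju_j$ for all $u$, with equality at $a$. In particular, $w_j\ge\Vert x_j\Vert$. Put $y_j=w_je_j$ and $Te_j=x_j/w_j$, with $0/0=0$. Then $\Vert Tv\Vert\le\Vert v\Vert$ for $v\ge0$. For general $v$, use the positive and negative parts of its real and imaginary parts.
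\end{proof}

\begin{lemma}\label{lem:series}
Let $f_k=T_kg_k$, $k\ge0$, be strongly integrable functions with $\Vert T_k\Vert\,\Vert g_k\Vert_1\le4^{-k}c$. Then $\sum_kf_k$ converges a.e.\ to a strongly integrable function $f=Tg$ with $\Vert T\Vert\,\Vert g\Vert_1\le C_pc$. The series can be integrated term by term over every measurable set.
\end{lemma}

\begin{proof}
Rescale so that $\Vert T_k\Vert\le2^{-k}$ and $\Vert g_k\Vert_1\le2^{-k}c$. Let $E$ be the $\ell_1$-sum of the domains of the $T_k$, and put $T((y_k)_k)=\sum_kT_ky_k$. Then $\Vert T\Vert^p\le\sum_k2^{-kp}$. The series $g=\sum_kg_k$ converges a.e.\ and in $L_1(\mu,E)$, and we apply $T$.
\end{proof}

In spaces such as $\ell_p$ and $H_p$, our two notions of integrability agree.

\begin{proposition}
If the dual of $\XX$ separates points, then $L_1^c(\mu,\XX)=L_1^s(\mu,\XX)$.
\end{proposition}

\begin{proof}
Let $f=hg$, with $g$ taking values in a compact disk $D$. The weak topology is Hausdorff, so it agrees with the original one on $2D$. Choose decreasing, absolutely convex, weakly open sets $W_k\ni0$ such that $W_k\cap2D$ lies in the ball of radius $4^{-k}$. By compactness, there are measurable maps $g_k\colon\Omega\to D$ with finite range and $g-g_k\in\frac12W_k$ everywhere. The values of $g_{k+1}-g_k$ lie in the absolutely convex set $W_k\cap2D$. So the operator that sends the unit vectors of a suitable $\ell_1^n$ to these values has norm at most $4^{-k}$. Now apply Lemma~\ref{lem:series} to $f-hg_0=\sum_kh(g_{k+1}-g_k)$.
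\end{proof}

Example~\ref{ex:drift} shows that the two notions differ in $L_p$, $0<p<1$.

\begin{question}
For which quasi-Banach spaces $\XX$ is $L_1^c(m,\XX)=L_1^s(m,\XX)$?
\end{question}

We next recall the integrals of \cite{AB}. Let $\mu$ be $\sigma$-finite, and let $\lambda$ be a symmetric function quasi-norm over $\NN$ that galbs $\XX$ and is $1$-concave. These two conditions mean that, for some $C$,
\[
\Big\Vert\sum_ja_jx_j\Big\Vert\le C\lambda(a),\qquad\sum_l\lambda(u_l)\le C\lambda\Big(\sum_lu_l\Big)
\]
for finite sums with $\Vert x_j\Vert\le1$ and with $a$ and $u_l$ non-negative. The space $\XX\otimes_\lambda L_1(\mu)$ is the completion of $\XX\otimes L_1(\mu)$ under the gauge
\[
\tau\mapsto\inf\Big\{\lambda\big((\Vert x_j\Vert\,\Vert f_j\Vert_1)_j\big)\colon\tau=\sum_{j=1}^nx_j\otimes f_j\Big\}.
\]
The formulas $J(x\otimes f)=xf$ and $I(x\otimes f)=x\int f\,d\mu$ define bounded maps from it into $L_1(\mu,\XX)$ and $\XX$. The $\lambda$-integral of $J\tau$ is $I\tau$, provided that $J\tau$ determines $I\tau$. Vogt's integral corresponds to the quasi-norm of $\ell_p$.

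\begin{proposition}\label{prop:tensor}
For every $\tau\in\XX\otimes_\lambda L_1(\mu)$, the function $J\tau$ is strongly integrable and $\int J\tau\,d\mu=I\tau$.
\end{proposition}

\begin{proof}
First let $\tau=\sum_{j=1}^nx_j\otimes f_j$ with $\Vert x_j\Vert=1$ and $a_j=\Vert f_j\Vert_1>0$. Then $\Phi_x(a)\le C^2\lambda(a)$. Lemma~\ref{lem:fin} gives $J\tau=Tg$, where $g=\sum_jy_jf_j$ and $\Vert T\Vert\,\Vert g\Vert_1\le4^{1/p}C^2\lambda(a)$. A general $\tau$ is the sum of a series of finite tensors whose $k$th term has gauge $O(4^{-k})$, and Lemma~\ref{lem:series} applies.
\end{proof}

So all the $\lambda$-integrals are restrictions of a single integral. They need not exhaust it.

\begin{example}
Let $\XX$ be the real space $L_p$, $0<p<1$, and let $(\gamma_n)$ be independent standard Cauchy variables in $L_p$. By $1$-stability, $e_n\mapsto\gamma_n$ extends to a bounded map on $\ell_1$. Choose disjoint sets $A_n\subseteq[0,1]$ whose measures $a_n$ satisfy $\sum_na_n\log(1/a_n)=\infty$. Then $f=\sum_n\gamma_n\chi_{A_n}$ is strongly integrable, and $\sum_na_n|\gamma_n|=\infty$ a.e.\ by the three-series theorem.

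Any $\lambda$ that galbs $L_p$ dominates the quasi-norm of $\ell_p$, as disjointly supported vectors show. If $f$ were $\lambda$-integrable, the preceding proof would give an expansion $f=\sum_jx_jf_j$ with $\sum_j\Vert x_j\Vert^p\Vert f_j\Vert_1^p<\infty$ that can be integrated, in blocks, over each $A_n$. Then $\sum_na_n|\gamma_n|\le\sum_j|x_j|\,\Vert f_j\Vert_1\in L_p$, a contradiction.
\end{example}

\subsection{Averaging operators}
We now work on $[0,1]$ and write $L_1^s(\XX)=L_1^s(m,\XX)$. Our aim is to recognize strong integrability without being given a Banach space.

\begin{definition}
An \emph{averaging operator} is a map of the form
\[
Pf=\frac1n\sum_{i=1}^nf\circ\sigma_i,
\]
where the $\sigma_i$ are measure-preserving Borel self-maps of $[0,1]$, not necessarily invertible. We denote the set of these operators by $\At$, and we put
\[
N(f)=\sup_{P\in\At}\Vert Pf\Vert_1\in[0,\infty],\quad f\in L_0(\XX).
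\]
\end{definition}

The set $\At$ contains the identity and is closed under composition. Its members are continuous on $L_0(\XX)$, and contractive on $L_1(m,E)$ for every Banach space $E$. Minkowski's inequality in $L_{1/p}$ gives $N(f+g)^p\le N(f)^p+N(g)^p$. Fatou's lemma gives
\begin{equation}\label{eq:fatou}
N(f)\le\liminf_kN(f_k)\quad\text{if $f_k\to f$ in measure.}
\end{equation}

\begin{lemma}\label{lem:simple}
Let $d=\sum_{j=1}^nx_j\chi_{B_j}$, where $(B_j)$ is a partition, and let $a_j=m(B_j)$. For each $P\in\At$ there is a partition such that the conditional expectation of $d$ with respect to it has the same distribution as $Pd$. Moreover,
\[
N(d)=\sup\Big\{\sum_l\Big\Vert\int_{A_l}d\,dm\Big\Vert\colon(A_l)\text{ is a partition}\Big\}=\Phi_x(a).
\]
\end{lemma}

\begin{proof}
Let $Pd=r^{-1}\sum_{i=1}^rd\circ\sigma_i$. Take a partition $(E_l)$ such that each $\sigma_i$ maps each $E_l$ into a single set $B_{j(i,l)}$. For every $j$, the numbers $m(E_l)/r$ with $j(i,l)=j$ add up to $a_j$. So there are disjoint sets $A_{i,l}\subseteq B_{j(i,l)}$ of measure $m(E_l)/r$. The set $A_l=\bigcup_iA_{i,l}$ has measure $m(E_l)$, and the average of $d$ over it is the value of $Pd$ on $E_l$. This proves the first assertion, and shows that $N(d)$ is at most the supremum.

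Conversely, given a partition, take a measure-preserving map $\sigma$ that acts ergodically on each of its sets. By the scalar ergodic theorem, $r^{-1}\sum_{i=1}^rd\circ\sigma^i$ converges a.e.\ to the conditional expectation of $d$. Fatou's lemma gives the reverse inequality. The last equality holds because $m$ has no atoms.
\end{proof}

The next lemma turns a bound in measure into a bound in $L_1$. The idea is to dilute each large value of a function with copies of a single small value. Only two vectors are then averaged, so the lack of convexity does no harm.

\begin{lemma}\label{lem:amp}
Let $f\in L_0(\XX)$ and $t>0$. If $N(f)>2^{1+1/p}t$, then there is $P\in\At$ with $m(\Vert Pf\Vert>t)\ge1/2$.
\end{lemma}

\begin{proof}
Put $c=2^{1/p}$. We may assume that $t=1$. Since $\At$ is closed under composition, we may also assume that $\Vert f\Vert_1>2c$. If $G=\{\Vert f\Vert\le1\}$ has measure at most $1/2$, the identity works. Suppose that $m(G)>1/2$.

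Let $A_k=\{kc<\Vert f\Vert\le(k+1)c\}$ for $k\in\NN$. Since $\Vert f\Vert_1\le c+c\sum_kk\,m(A_k)$, there are $r\in\NN$ and sets $B_k\subseteq A_k$ with $\sum_{k=1}^rk\,m(B_k)=1/2$. Choose disjoint sets $G_k\subseteq G$ with $m(G_k)=(k-1)m(B_k)$. The complement $R$ of all the sets $B_k$ and $G_k$ has measure $1/2$.

Put $n=r!$, and define a random point $\xi\in[0,1]^n$ as follows.
\begin{itemize}[leftmargin=*]
\item With probability $k\,m(B_k)$, draw $u$ uniformly from $B_k$ and, if $k>1$, draw $v$ uniformly from $G_k$. Let $n/k$ coordinates equal $u$ and the others equal $v$.
\item With probability $1/2$, let all the coordinates equal one point drawn uniformly from $R$.
\end{itemize}
The average of the laws of the $n$ coordinates is $m$. After an independent uniform cyclic shift of the coordinates, each of them has law $m$. The law of the shifted point is the image of $m$ under a Borel map $(\sigma_i)_{i=1}^n$, and this map defines $P\in\At$. The function $Pf$ is distributed as $n^{-1}\sum_if(\xi_i)$. The first alternative has total probability $1/2$, and when it occurs
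\[
\Big\Vert\frac1n\sum_{i=1}^nf(\xi_i)\Big\Vert^p=\Big\Vert\frac1kf(u)+\Big(1-\frac1k\Big)f(v)\Big\Vert^p>c^p-1=1.\qedhere
\]
\end{proof}

\subsection{Laws of large numbers}
\begin{definition}
A \emph{law of large numbers} is a sequence $(P_k)$ in $\At$ such that $(P_k\chi_A)$ converges in measure for every Borel set $A$. A function $f\in L_0(\XX)$ \emph{obeys} it if $(P_kf)$ converges in measure.
\end{definition}

Means of independent samples and ergodic averages are examples. The limits are not required to be constant. Since averaging operators are contractions on $L_1$, it suffices that $(P_k\varphi)$ converge in $L_1$ for every $\varphi\in C[0,1]$.

\begin{theorem}\label{thm:lln}
For $f\in L_0(\XX)$, the following are equivalent.
\begin{enumerate}
\item\label{lln:s} $f$ is strongly integrable.
\item\label{lln:N} There are simple functions $d_j$ with $\lim_jN(f-d_j)=0$.
\item\label{lln:l} $f$ obeys every law of large numbers.
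\end{enumerate}
Moreover, $(L_1^s(\XX),N)$ is a $p$-Banach space, and for $f$ in this space
\begin{equation}\label{eq:equiv}
N(f)\le\inf\{\Vert T\Vert\,\Vert g\Vert_1\colon f=Tg\}\le C_pN(f).
\end{equation}
\end{theorem}

\begin{proof}
The identity $P(Tg)=T(Pg)$ gives the first inequality in \eqref{eq:equiv}. Approximating $g$ by simple functions, we see that \ref{lln:s} implies \ref{lln:N}.

Assume \ref{lln:N}, with $f\ne0$. Then $0<N(f)<\infty$, and we may suppose that $d_0=0$ and $N(f-d_k)\le4^{-k}N(f)$. By Lemmas~\ref{lem:fin} and~\ref{lem:simple}, $d_{k+1}-d_k=T_kg_k$ with $\Vert T_k\Vert\,\Vert g_k\Vert_1\le C_p4^{-k}N(f)$. Lemma~\ref{lem:series} yields \ref{lln:s} and the second inequality in \eqref{eq:equiv}. Simple functions obey every law of large numbers $(P_k)$, and $\sup_k\Vert P_kf-P_kd_j\Vert_1\le N(f-d_j)$. So $(P_kf)$ is Cauchy in measure, and \ref{lln:l} holds too.

Now assume \ref{lln:l}. We first find the candidates $d_j$. Let $\rho_{j,l}$ be the map that rotates each dyadic interval of length $2^{-j}$, regarded as a circle, by $2^{-j-l}$. Define $Q_{j,l}\in\At$ by
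\[
Q_{j,l}h=2^{-l}\sum_{i=1}^{2^l}h\circ\rho_{j,l}^{\,i}.
\]
On continuous functions these are Riemann sums, so $(Q_{j,l})_{l=1}^\infty$ is a law of large numbers. Let $d_j=\lim_lQ_{j,l}f$. This function is invariant under every $\rho_{j,l}$. Dyadic rotations act ergodically on the circle, so $d_j$ is a.e.\ constant on each dyadic interval of length $2^{-j}$.

Suppose that $N(f-d_j)$ does not tend to zero. By Lemma~\ref{lem:amp}, there is $t>0$ such that, for all $j$ in an infinite set $M$, some $P_j\in\At$ satisfies $m(\Vert P_jf-P_jd_j\Vert>t)\ge1/2$. Since $P_j$ is continuous on $L_0(\XX)$, we can choose $l$ so large that $Q_j=Q_{j,l}$ satisfies
\begin{equation}\label{eq:bad}
m(\Vert P_jf-P_jQ_jf\Vert>t)\ge1/3,\quad j\in M.
\end{equation}

We next rearrange these operators into a law of large numbers. If $P_j$ is given by $\sigma_1,\dots,\sigma_n$, let $\nu_j(s)=n^{-1}\sum_i\delta_{\sigma_i(s)}$. Each $\nu_j$ is a random element of the compact metrizable space $\Pt([0,1])$. After shrinking $M$, the sequence $(\nu_j)_{j\in M}$ converges in distribution. By Skorokhod's representation theorem, it has copies $\nu_j'$ that converge almost surely. By the transfer theorem, on an extension of the probability space we can write $\nu_j'=\nu_j(\tau_j)$ with each $\tau_j$ uniform on $[0,1]$ (see \cite[Theorem~4.30 and Corollary~6.11]{Kallenberg}). We realize the sequence $(\tau_j)$ on $([0,1],m)$. Then the $\tau_j$ are measure-preserving maps, and $(\nu_j\circ\tau_j)_{j\in M}$ converges a.e.

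Define $R_j\in\At$ by $R_jh=(P_jh)\circ\tau_j$. If $\varphi$ is continuous, then $(R_j\varphi)_{j\in M}$ converges boundedly a.e. Moreover,
\[
\Vert R_jQ_j\varphi-R_j\varphi\Vert_\infty\le\Vert Q_j\varphi-\varphi\Vert_\infty\to0,
\]
because the maps that define $Q_j$ move points by at most $2^{-j}$. Hence the sequence obtained by interlacing $(R_j)_{j\in M}$ and $(R_jQ_j)_{j\in M}$ is a law of large numbers. By \ref{lln:l}, $R_jf-R_jQ_jf\to0$ in measure. But this function is distributed as $P_jf-P_jQ_jf$, which contradicts \eqref{eq:bad}. So \ref{lln:N} holds.

Finally, an $N$-Cauchy sequence in $L_1^s(\XX)$ converges in measure. By \eqref{eq:fatou}, it converges with respect to $N$, and its limit satisfies \ref{lln:N}.
\end{proof}

\section{Optimality and the fundamental theorem of calculus}\label{sec:ftc}
\noindent
To speak of a largest theory of integration we must say which theories compete.

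\begin{definition}
An \emph{integration space} for $\XX$ is an $F$-space $\YY$, continuously embedded in $L_0(\XX)$, with the following properties.
\begin{enumerate}[label=(I.\arabic*)]
\item\label{I:d} The simple functions form a dense subspace of $\YY$.
\item\label{I:ri} The topology of $\YY$ is given by an $F$-norm or a quasi-norm that takes equal values at simple functions with the same distribution.
\item\label{I:c} For each $t\in[0,1]$, the map $d\mapsto\int_0^td\,dm$ on simple functions extends to a continuous linear map $f\mapsto F_f(t)$ from $\YY$ into $\XX$.
\end{enumerate}
We call $F_f$ the \emph{primitive} of $f$.
\end{definition}

The spaces of integrable functions on $[0,1]$ of Bochner, of Vogt, and of Ansorena and Bello are of this kind. No tensor structure is required, nor that $\Vert f(\cdot)\Vert$ be integrable.

\begin{lemma}\label{lem:all}
Let $d$ be a simple function and $s>0$. If $N(d)>4^{1+1/p}s$, then there is a partition such that the average of $d$ over each of its sets has quasi-norm greater than $s$. The sets can be taken of arbitrarily small measure.
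\end{lemma}

\begin{proof}
By Lemmas~\ref{lem:amp} and~\ref{lem:simple}, there are disjoint sets $A_1,\dots,A_r$ of total measure $\beta\ge1/2$ over which $d$ has averages $x_l$ with $\Vert x_l\Vert>2^{1+1/p}s$. Let $R$ be the complement of their union, and let $z=\int_Rd\,dm$. If $\Vert z\Vert>s$, the partition $(A_1,\dots,A_r,R)$ works.

Otherwise, split $R$ into sets $R_l$, where $R_l$ takes the proportion $m(A_l)/\beta$ of each level set of $d$ in $R$. The set $A_l\cup R_l$ has measure $m(A_l)/\beta$, and the average of $d$ over it is $\beta x_l+z$. We have $\Vert\beta x_l+z\Vert^p>2s^p-s^p=s^p$.

Splitting the sets of a partition in the same proportional way makes them small and keeps the averages.
\end{proof}

\begin{theorem}\label{thm:opt}
Let $\XX$ be a quasi-Banach space. Then $L_1^s(\XX)$ is an integration space, and $F_f'=f$ a.e.\ for every $f\in L_1^s(\XX)$. If $\YY$ is any integration space for $\XX$, exactly one of the following holds.
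\begin{enumerate}
\item\label{opt:in} $\YY\subseteq L_1^s(\XX)$ continuously, and primitives in $\YY$ agree with those in $L_1^s(\XX)$.
\item\label{opt:out} For all $f$ in a dense $G_\delta$ subset of $\YY$,
\[
\limsup_{s\to t}\frac{\Vert F_f(s)-F_f(t)\Vert}{|s-t|}=\infty\quad\text{for every }t\in[0,1].
\]
\end{enumerate}
\end{theorem}

\begin{proof}
The space $L_1^s(\XX)$ is complete and satisfies \ref{I:d} by Theorem~\ref{thm:lln}, and it embeds continuously in $L_0(\XX)$ because $\Vert f\Vert_1\le N(f)$. It satisfies \ref{I:ri} by Lemma~\ref{lem:simple}, and \ref{I:c} by \eqref{eq:T} and \eqref{eq:equiv}. The differentiation theorem for the Bochner integral and \eqref{eq:T} give $F_f'=f$ a.e. In particular, \ref{opt:in} and \ref{opt:out} exclude each other.

Suppose that $N$ is bounded on the simple functions in some neighborhood of zero in $\YY$. Then the identity on simple functions extends to a continuous linear map from $\YY$ into $L_1^s(\XX)$. Both spaces embed continuously in $L_0(\XX)$, so this map is the inclusion. The primitives agree by density, and \ref{opt:in} holds.

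Suppose now that there is no such neighborhood. For $k\in\NN$, let $O_k$ be the set of all $f\in\YY$ for which there are points $0=t_0<\dots<t_r=1$ with
\[
t_l-t_{l-1}<\frac1k,\qquad\Vert F_f(t_l)-F_f(t_{l-1})\Vert>k(t_l-t_{l-1}),\quad1\le l\le r.
\]
By \ref{I:c}, $O_k$ is open. To see that it is dense, fix a simple function $e$ and $\varepsilon>0$. The convex hull of the range of $e$ lies in a ball of some radius $C$. By Lemma~\ref{lem:all}, there are a simple function $d$ with $\Vert d\Vert_\YY<\varepsilon$ and a partition $(A_l)_{l=1}^r$, with $m(A_l)<1/k$, such that the average of $d$ over each $A_l$ has quasi-norm greater than $(k^p+C^p)^{1/p}$. Divide $[0,1]$ into consecutive intervals $I_l$ of length $m(A_l)$. Let $d'$ be a simple function that is distributed on each $I_l$ as $d$ is on $A_l$. Then $\Vert d'\Vert_\YY<\varepsilon$ by \ref{I:ri}, and $e+d'\in O_k$. In view of \ref{I:d}, $O_k$ is dense.

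By Baire's theorem, $\bigcap_kO_k$ is a dense $G_\delta$ set. Let $f$ belong to it, and let $t\in[0,1]$ and $k\in\NN$. The point $t$ lies in a closed interval of length less than $1/k$ over which the difference quotient of $F_f$ has quasi-norm greater than $k$. That quotient is a convex combination of at most two difference quotients based at $t$. One of them has quasi-norm at least $2^{-1/p}k$. This proves \ref{opt:out}.
\end{proof}

Thus $L_1^s(\XX)$ is the largest integration space in which the fundamental theorem of calculus holds. It remains the largest if we only ask each primitive to be differentiable at one point.

\end{document}
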